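\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}

\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\hn}{\mathcal{H}^{n-1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\De}{\Delta_\ep}
\newcommand{\wto}{\rightharpoonup}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\osc}{osc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\title{Finite Difference Approximation\\ of the Mumford--Shah Gradient Flow}
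\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We obtain the gradient flow of the Mumford--Shah functional, with
moving discontinuity set and in every dimension, as the limit of an explicit
minimizing movement for a finite difference functional of De Giorgi type.
For all bounded data of finite energy the scheme subconverges to a global
dissipative solution, which is a distributional solution if no energy is lost
in the limit. We prove weak-strong uniqueness for dissipative solutions, and
deduce that the scheme converges unconditionally to the classical solution as
long as the latter exists.

\medskip\noindent\textbf{AMS subject classifications:} 49J45, 53E10, 35R35, 65M12.

\medskip\noindent\textbf{Key words:} free discontinuity problems, gradient
flows, non-local functionals, thresholding, calibrations.
\end{abstract}

\section{Introduction}

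The Mumford--Shah functional \cite{ms}, which we consider on the torus
$\T=\R^n/\mathbb Z^n$,
\[
MS(u)=\int_\T|\nabla u|^2\,dx+\hn(S_u),
\]
depends on a function $u$ and on its jump set $S_u$. A steepest descent should
move both of them. Formally, this leads to the system
\begin{equation}\label{flow}
\begin{cases}
\partial_tu=\Delta u&\text{outside }S_{u(t)},\\
\partial_\nu u^+=\partial_\nu u^-=0&\text{on }S_{u(t)},\\
V=-\dv^\tau\nu+|\nabla u^+|^2-|\nabla u^-|^2&\text{on }S_{u(t)},
\end{cases}
\end{equation}
where $\nu$ is the normal pointing to the side of the trace $u^+$, $V$ is the
normal velocity of the jump set, and $\dv^\tau\nu$ is its mean curvature. This
system has no comparison principle, and its last term is not controlled by the
energy.

De Giorgi proposed to approximate $MS$ by the non-local functionals
\begin{equation}\label{dg}
\frac1\ep\iint\arctan\Big(\frac{(u(x+\ep\xi)-u(x))^2}{\ep}\Big)
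e^{-|\xi|^2}\,d\xi\,dx .
\end{equation}
Their $\Gamma$-convergence was proved by \textsc{Gobbino} \cite{g1}, and the
method was extended to large classes of free discontinuity problems by
\textsc{Gobbino} and \textsc{Mora} \cite{gm} (see \cite{bdstv} for recent
developments). One of the motivations given in \cite{gm} is the study of
evolution problems. In this direction the following results are known.
\begin{itemize}
\item For $n=1$, the $L^2$-gradient flows of finite difference functionals
converge, for large classes of data, to the heat equation with Neumann
conditions at the jumps \cite{g2}.
\item For $n\ge2$, minimizing movements of $MS$ in $L^2$ are studied in
\cite{cd,morini}. Displacing a jump at positive speed has infinite cost in this
metric, and for regular data the jump set stays at rest for a short time
\cite{morini}.
\item The gradient flow of the Ambrosio--Tortorelli functional is studied for
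fixed $\ep$ in \cite{fp,rak}. The limit of a unilateral version, in which cracks
can only grow, is studied in \cite{bm}.
\item For piecewise constant functions \eqref{flow} is the mean curvature flow,
which is approximated by thresholding \cite{mbo,evans,bg,sy}. \textsc{Esedo\=glu}
and \textsc{Otto} \cite{eo} recognized thresholding as a minimizing movement.
\textsc{Laux} and \textsc{Otto} \cite{lo1,lo2} used this to prove convergence to
weak solutions, assuming convergence of the energies.
\end{itemize}
To our knowledge, no approximation has been proved to converge to the full
system \eqref{flow} when $n\ge2$, even conditionally or for a short time. This
is the problem solved in the present paper.

We replace the arctangent in \eqref{dg} by an exponential. Let $\gamma$ and
$\gamma_2$ be the centered Gaussian measures on $\R^n$ with covariance matrices
$\mathrm{Id}$ and $2\,\mathrm{Id}$, and let
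\begin{equation}\label{Eep}
\begin{gathered}
\lambda=\pi^{-1/2},\qquad \kappa(r)=e^{-\lambda r^2/\ep},\\
E_\ep(u)=\frac1{2\lambda\ep}\int_\T\int_{\R^n}
\big(1-\kappa(u(x+\ep\xi)-u(x))\big)\,d\gamma_2(\xi)\,dx .
\end{gathered}
\end{equation}
With time step $h=\ep^2$, we define a sequence $\{u^k\}$ by requiring that
\begin{equation}\label{scheme}
u^{k+1}(x)\quad\text{maximizes}\quad
z\longmapsto\int_{\R^n}\kappa\big(z-u^k(x+\ep\xi)\big)\,d\gamma_2(\xi),
\end{equation}
and we set $u_\ep(t)=u^k$ for $kh\le t<(k+1)h$. Any measurable choice of the
maximizer is allowed. In image processing, \eqref{scheme} is the mode filter of
the smoothed local histogram (see \cite{wb}, and \cite{bcm,ww} for expansions of
related filters at smooth points). It is a minimizing movement for $E_\ep$. We
prove that, for every $n\ge1$ and every bounded $u_0$ with $MS(u_0)<+\infty$,
the scheme starting from $u_0$ has the following properties.
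\begin{enumerate}
\item[(E1)] Up to subsequences, $\{u_\ep\}$ converges for all times to a
\emph{dissipative solution} of \eqref{flow} (Theorem \ref{thm:conv}).
\item[(E2)] If the energies converge, the limit is a distributional solution and
satisfies the sharp energy inequality (Theorem \ref{thm:weak}). No regularity is
required of the jump set, so junctions, crack tips and changes of topology are
allowed.
\item[(E3)] If \eqref{flow} has a classical solution on $[0,T]$, then every
dissipative solution coincides with it. In particular the whole family
$\{u_\ep\}$ converges to it on $[0,T]$, and so do the energies (Theorem
\ref{thm:main}).
\end{enumerate}
Statements (E1) and (E3) need no assumption on the approximating sequence.
Statement (E2) is conditional, as in \cite{lo1}, and we do not know how to remove
its hypothesis. The classical solutions in (E3) have a smooth closed jump set
and a non-vanishing jump. We do not treat the $L^2$-gradient flow of \eqref{dg}.

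Since $\kappa$ is positive definite, \eqref{scheme} is a convolution followed by
a projection onto a curve in a Hilbert space. This extends the structure found
in \cite{eo} (see also \cite{ly}) to a continuum of phases. The main new step is
to represent an arbitrary functional $\int g(x,u)\,dx$ on this Hilbert space so
that its gradient is asymptotically correct both in the bulk and across the
jumps. The error is almost linear in the energy lost in the limit, which is just
enough for a Gronwall argument. This representation plays the role of the
Modica--Mortola trick in \cite{fls}. Our notion of solution is inspired by
\cite{lions,hl}. The proof of uniqueness combines the relative entropy method of
\cite{fhls} with the static calibrations of \cite{abd,mm,morini}.

In \S\,\ref{s:prel} we define the three notions of solution. In
\S\,\ref{s:energy} we study $E_\ep$ and its first variation, and in
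\S\,\ref{s:lift} the Hilbert space representation. Properties (E1) and (E2) are
proved in \S\,\ref{s:conv}, and (E3) in \S\,\ref{s:uniq}. We conclude in
\S\,\ref{s:ex} with some examples.

\section{Preliminaries}\label{s:prel}

Functions on $\T$ are identified with periodic functions on $\R^n$. Integrals in
$dx$ are over $\T$ unless otherwise stated.

\subsection{Functions of bounded variation}
We refer to \cite{afp} for the spaces $BV$ and $SBV$. For a bounded
$u\in BV(\T)$ we denote by $S_u$ the set of approximate jump points, by
$u^+>u^-$ the traces, and by $\nu$ the unit normal pointing to the side of
$u^+$. We set $MS=+\infty$ outside $SBV(\T)$. If $f(x,z)$ is of class $C^1$, we
write $[f]=f(x,u^+)-f(x,u^-)$. The chain rule \cite[Theorem 3.96]{afp} reads
\begin{equation}\label{chain}
D\big(f(\cdot,u)\big)=(\nabla_xf+f_z\nabla u)\,dx+f_z\,D^cu+[f]\,\nu\,\hn\lfloor S_u .
\end{equation}
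Here and below, functions of $(x,z)$ are evaluated at $z=u(x)$ when no argument
is shown.

\subsection{Variations and potentials}
A \emph{variation} is a pair $b=(X,\varphi)$, where $X(x)\in\R^n$ and
$\varphi(x,z)\in\R$ are smooth. For small $s$ it deforms $u$ into the function
$T_su$ defined by
\[
T_su(x+sX(x))=u(x)+s\varphi(x,u(x)).
\]
A \emph{potential} is a smooth function $g(x,z)$, and we set
$G(u)=\int g(x,u)\,dx$. If $u$ is bounded and $MS(u)<+\infty$, the derivatives of
$MS(T_su)$ and $G(T_su)$ at $s=0$ are
\begin{align*}
\delta MS(u,b)&=\int\Big(|\nabla u|^2\dv X-2\nabla u\cdot\nabla X\,\nabla u
+2\nabla u\cdot(\nabla_x\varphi+\varphi_z\nabla u)\Big)dx\\
&\qquad+\int_{S_u}\dv^\tau X\,d\hn,\\
\delta G(u,b)&=\int\big(g\dv X+X\cdot\nabla_xg+g_z\varphi\big)\,dx,
\end{align*}
where $\dv^\tau X=\dv X-\nu\cdot\nabla X\,\nu$. A \emph{velocity} at $u$ is a pair
$\bv=(w,V)\in L^2(\T)\times L^2(S_u)$, with the Hilbert norm
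\[
|\bv|_u^2=2\int w^2\,dx+\int_{S_u}V^2\,d\hn .
\]
Variations and potentials determine the velocities
\[
\bb=(\varphi-X\cdot\nabla u,\;X\cdot\nu),\qquad \bg=(g_z/2,\;-[g]).
\]
Applying \eqref{chain} to $gX$ we find that
$\delta G(u,b)=\langle\bg,\bb\rangle_u$. Thus $\bg$ is the gradient of $G$.

\subsection{Notions of solution}
Now $b$ and $g$ may also depend smoothly on $t$. A \emph{curve} is a uniformly
bounded function $u\in C([0,+\infty[;L^2(\T))$ with $\sup_tMS(u(t))<+\infty$. The
objects $\nabla u$, $u^\pm$, $\nu$, $\hn\lfloor S_u$ are obtained from $u(t)$ by
limits of averages, hence they are measurable in $t$. We denote by $\mathcal V$
the Hilbert space of time-dependent velocities with
$\|\bv\|^2_{\mathcal V}=\int_0^{\infty}|\bv|^2_{u(t)}\,dt<+\infty$.

\begin{defn}
A \emph{classical solution} on $[0,T]$ is a function $u^*$ whose jump set $K_t$
is a smooth compact hypersurface without boundary (possibly empty or
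disconnected), depending smoothly on $t\in[0,T]$. We require that $u^*$ is smooth
in $(x,t)$ up to each side of $K_t$, that its two traces differ at every point of
$K_t$, and that \eqref{flow} holds.
\end{defn}

\begin{defn}
A curve $u$ is a \emph{distributional solution} if there exists
$\bv\in\mathcal V$ such that
\begin{align}
\int_0^\infty\Big(\int g_t\,dx+\langle\bg,\bv\rangle_u\Big)dt&=0,\label{W1}\\
\int_0^\infty\Big(\delta MS(u,b)+\langle\bb,\bv\rangle_u\Big)dt&=0\label{W2}
\end{align}
for all $g$ and $b$ compactly supported in time in $]0,+\infty[$.
\end{defn}

Equation \eqref{W1} says that $w$ is the time derivative of $u$ outside the jump
set, and that $V$ is the normal velocity of this set. Equation \eqref{W2} with
$X=0$ is the weak form of the first two lines of \eqref{flow}, and the fields $X$
give the third one.

\begin{defn}\label{d:diss}
Let $u$ be a curve, and let $\cE:[0,+\infty[\to\R$ be non-increasing. We assume
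that the \emph{defect} $\cD(t)=\cE(t)-MS(u(t))$ is non-negative for every $t$,
and that $\cD(0)=0$. The pair $(u,\cE)$ is a \emph{dissipative solution} if for
every $b$, $g$ and $T$ there exists $C$ such that
\begin{multline}\label{diss}
\Big[\cE(t)+G(t,u(t))\Big]_{t_1}^{t_2}\le\int_{t_1}^{t_2}\Big(\delta MS(u,b)
+\delta G(u,b)+\int g_t\,dx\\
+16\,|\bb-\bg|_u^2+C\big(L\cD+e^{-L/8}\big)\Big)dt
\end{multline}
for all $0\le t_1<t_2\le T$ and all $L\ge4$.
\end{defn}

To motivate \eqref{diss}, let us take a classical solution with velocity $\bv$,
and $\cE=MS(u)$. Then the first three terms in the integral, plus
$\frac12|\bb-\bg|_u^2$, exceed the derivative of $\cE+G$ exactly by
$\frac12|\bv-\bb|_u^2+\frac12|\bv-\bg|_u^2$. The value of the constant $16$ is
not important.

\section{The Functionals $E_\ep$}\label{s:energy}

In this section and in the next one time plays no role. We consider functions
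with $|u|\le M$ and $E_\ep(u)\le E_0$. Constants denoted by $C$ may depend on $n$,
$M$, $E_0$ and the test functions, but \emph{never on $\ep$ or $L$}. Terms denoted
by $o(1)$ or $O_L(\cdot)$, and the meaning of ``$\ep$ small'', may depend on $L$.

A \emph{bond} is a point $(x,\xi)\in\T\times\R^n$. We set
\[
\fm=dx\otimes\gamma_2,\qquad \De u(x,\xi)=u(x+\ep\xi)-u(x),\qquad
e_\ep=\frac{1-\kappa(\De u)}{2\lambda\ep}.
\]
Thus $E_\ep(u)=\int e_\ep\,d\fm$, and $e_\ep$ is comparable to
$(\De u/\ep)^2\wedge(1/\ep)$. For $a\in\R$ we define $\Phi(a)\in H:=L^2(\R)$ by
\[
\Phi(a)(z)=\Big(\frac{4\lambda}{\pi\ep}\Big)^{1/4}e^{-2\lambda(z-a)^2/\ep}.
\]
Denoting by $|\cdot|$ the norm of $H$ as well, we have that
\begin{equation}\label{Phi}
\begin{gathered}
\langle\Phi(a),\Phi(a')\rangle=\kappa(a-a'),\qquad
\Phi'(a)=\frac{4\lambda}{\ep}(z-a)\Phi(a),\\
|\Phi'|^2=\frac{2\lambda}\ep,\qquad |\Phi''|\le\frac C\ep .
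\end{gathered}
\end{equation}

\subsection{Statement of the results}
The first lemma is the counterpart of the pointwise estimate and of the
compactness theorem of \cite{g1,gm}.

\begin{lemma}\label{l:basic}
\begin{enumerate}
\item[(i)] $E_\ep(u)\le MS(u)$.
\item[(ii)] $\int e_\ep(x,\xi)\,dx\le C(1+|\xi|^2)E_\ep(u)$ for every $\xi$.
\item[(iii)] If $\ep\to0$, $|u_\ep|\le M$ and $E_\ep(u_\ep)\le E_0$, then
$\{u_\ep\}$ has a subsequence converging in $L^2(\T)$.
\end{enumerate}
\end{lemma}

We say that $\{u_\ep\}$ is an \emph{admissible sequence} if $\ep\to0$,
$|u_\ep|\le M$, $u_\ep\to u$ in $L^2(\T)$, and $E_\ep(u_\ep)\to\cE\le E_0$. In this
case we set $\cD=\cE-MS(u)$. The next result describes where the defect $\cD$ is
located.

\begin{prop}\label{p:struct}
Let $\{u_\ep\}$ be admissible. Then $u\in SBV(\T)$ and $\cD\ge0$. Moreover, up to
subsequences, there exist $\eta_\ep\to0$, with $\eta_\ep\ge\ep^{1/4}$, and
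non-negative measures $\sigma_1,\sigma_2$ on $\T\times\R^n$, whose masses add up
to $\cD$, with the following properties. Setting
\[
\cS=\{|\De u_\ep|\le\eta_\ep\sqrt\ep\},\qquad q_\ep=\frac{\De u_\ep}\ep\,1_{\cS},\qquad
\mu_u=\frac{|\xi\cdot\nu|}{2\lambda}\,\hn\lfloor S_u\otimes\gamma_2,
\]
we have that
\begin{enumerate}
\item[(i)] $q_\ep\wto\xi\cdot\nabla u$ weakly in $L^2(\fm)$;
\item[(ii)] $\frac12(q_\ep-\xi\cdot\nabla u)^2\fm\wto\sigma_1$ and
$e_\ep1_{\cS^c}\fm\wto\mu_u+\sigma_2$, and
\[
e_\ep\fm\wto\tfrac12(\xi\cdot\nabla u)^2\fm+\mu_u+\sigma_1+\sigma_2;
\]
\item[(iii)] $\limsup\ep^{-2}\int_{\cS^c}(\De u_\ep)^2\kappa(\De u_\ep)\,d\fm\le C\cD$.
\end{enumerate}
\end{prop}

By Lemma \ref{l:basic}(ii), the convergences in (ii) hold against continuous
functions with polynomial growth in $\xi$.

\begin{prop}\label{p:var}
Let $\delta E_\ep(u,b)$ be the derivative of $E_\ep(T_su)$ at $s=0$. Then
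$|\delta E_\ep(u,b)|\le C$, and for $h=\ep^2$
\begin{equation}\label{taylorE}
E_\ep(T_hu)=E_\ep(u)+h\,\delta E_\ep(u,b)+O(h\ep).
\end{equation}
For every admissible sequence and every $L\ge4$,
\[
\limsup|\delta E_\ep(u_\ep,b)-\delta MS(u,b)|\le C\big(L\cD+e^{-L/8}\big).
\]
\end{prop}

\subsection{Proofs}
\begin{proof}[Proof of Lemma \ref{l:basic}]
(i) Let $MS(u)<+\infty$. By slicing and Jensen's inequality, for almost every bond
\[
e_\ep\le\frac12\int_0^1(\xi\cdot\nabla u(x+s\ep\xi))^2\,ds
+\frac{\#\big(S_u\cap[x,x+\ep\xi]\big)}{2\lambda\ep}.
\]
We integrate, and use that $\int(\xi\cdot p)^2d\gamma_2=2|p|^2$ and
$\int|\xi\cdot\nu|\,d\gamma_2=2\lambda$.

(ii) The function $N(\xi)=\|\Phi(u(\cdot+\ep\xi))-\Phi(u)\|_{L^2(\T;H)}$ is
subadditive, and $N^2=4\lambda\ep\int e_\ep\,dx$. If $|\xi|\le1$ we average
$N(\xi)^2\le2N(\zeta)^2+2N(\xi-\zeta)^2$ over $|\zeta|\le1$, and obtain that
$N(\xi)^2\le C\ep E_\ep(u)$. A general $\xi$ is the sum of at most $1+|\xi|$ such
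vectors.

(iii) Since $|\De u_\ep|/\ep\le C(1+e_\ep)$, from (ii) we obtain that
$\|u_\ep(\cdot+v)-u_\ep\|_{L^1}\le C(|v|+\ep)$ for every $v\in\R^n$. The
conclusion follows from the Kolmogorov--Riesz criterion.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:struct}]
We use the idea of \cite{am}. For rational $K>0$ let
\[
q^K_\ep=\ep^{-1}\De u_\ep\,1_{\{|\De u_\ep|\le K\sqrt\ep\}},\qquad
m^K_\ep=\ep^{-1}1_{\{|\De u_\ep|>K\sqrt\ep\}}.
\]
Both $(q_\ep^K)^2$ and $m_\ep^K$ are bounded by $C_Ke_\ep$. Hence we can assume
that $q_\ep^K\wto q^K$ in $L^2(\fm)$, and that $m^K_\ep\fm\wto m^K$ as measures.

Let $f\in C^2(\R)$, and let $\osc f$ be its oscillation on $[-M,M]$. In the sense
of distributions $\ep^{-1}\De f(u_\ep)\,\fm\to\xi\cdot Df(u)\otimes\gamma_2$. On
the first set of bonds $\ep^{-1}\De f(u_\ep)=(f'(u_\ep)+o(1))q^K_\ep$, while on
the second one its modulus is at most $(\osc f)m_\ep^K$. Therefore
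\begin{equation}\label{AM}
\big|\xi\cdot Df(u)\otimes\gamma_2-f'(u)q^K\fm\big|\le(\osc f)\,m^K .
\end{equation}
The choice $f(z)=z$ shows that $u\in BV(\T)$. By \eqref{chain}, outside
$S_u\times\R^n$ the left-hand side of \eqref{AM} is
$|f'(u)|\,|\xi\cdot Du\otimes\gamma_2-q^K\fm|$. We add the inequalities for
$f=j^{-1}\sin(jz)$ and $f=j^{-1}\cos(jz)$, and we let $j\to\infty$. It follows
that $D^cu=0$ and $q^K=\xi\cdot\nabla u$. On $S_u\times\R^n$ the left-hand side is
$2\lambda|[f]|\mu_u$. We let $f$ vary in a countable family of $[0,1]$-valued
functions such that any two distinct numbers are sent to $0$ and $1$ by some
member. This gives $m^K\ge2\lambda\mu_u$.

The functions $q_\ep^K$ with $K\le1$ are bounded in $L^2(\fm)$. Thus (i) holds if
$\eta_\ep\to0$ slowly enough. On $\cS$ we have $e_\ep=(\frac12+o(1))q_\ep^2$. On
$\cS^c$ we have $2\lambda e_\ep\ge(1-e^{-\lambda K^2})m_\ep^K$ for every $K$ and
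small $\ep$. This proves (ii), and taking total masses we find that
$\cE=MS(u)+(\sigma_1+\sigma_2)(\T\times\R^n)$.

It remains to prove (iii). The integrand is at most $Ce_\ep$. The energy of the
bonds in $\cS^c$ with $|\De u_\ep|\le K\sqrt\ep$ is asymptotically at most
$\cD+e^{-\lambda K^2}\hn(S_u)$. On the other bonds of $\cS^c$ the integrand is at
most $CK^2e^{-\lambda K^2}e_\ep$, for $K$ large. We conclude by letting
$K\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:var}]
Let $k$ be the density of $\gamma_2$, let $J_s=\det(\mathrm{Id}+s\nabla X)$, and
let $\De\varphi$ be the increment of $\varphi(\cdot,u)$. Changing variables at
both ends of each bond,
\[
E_\ep(T_su)=\frac1{2\lambda\ep}\iint\big(1-\kappa(\De u+s\De\varphi)\big)
\,k\Big(\xi+s\frac{\De X}\ep\Big)J_s(x)J_s(x+\ep\xi)\,d\xi\,dx .
\]
We have $|\De X|\le C\ep|\xi|$ and $|\De\varphi|\le C(|\De u|+\ep|\xi|)$. Hence,
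for small $s$, the first two $s$-derivatives of $\kappa(\De u+s\De\varphi)$ are
bounded by $C(1+|\xi|^2)$. The second derivative of $E_\ep(T_su)$ is therefore
$O(1/\ep)$, which proves \eqref{taylorE}. Moreover
\begin{equation}\label{dE}
\delta E_\ep(u,b)=\int Pe_\ep\,d\fm
+\frac1{\ep^2}\int\De u\,\kappa(\De u)\,\De\varphi\,d\fm+O(\ep),
\end{equation}
where $P=2\dv X-\frac12\xi\cdot\nabla X\,\xi$. Both integrals are bounded, by
Lemma \ref{l:basic}(ii).

We pass to the limit in the first one by Proposition \ref{p:struct}(ii).
Computing Gaussian moments we find that
\[
\frac12\int(\xi\cdot p)^2P\,d\gamma_2=|p|^2\dv X-2p\cdot\nabla X\,p,\qquad
\frac1{2\lambda}\int|\xi\cdot\nu|P\,d\gamma_2=\dv^\tau X .
\]
The $\xi$-marginal of $\sigma_1+\sigma_2$ is at most $C(1+|\xi|^2)\gamma_2$.
Splitting at $|\xi|^2=L$, we see that
$\int|P|\,d(\sigma_1+\sigma_2)\le C(L\cD+e^{-L/8})$.

In the second term of \eqref{dE}, the contribution of $\cS$ is
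$\int q_\ep(\xi\cdot\nabla_x\varphi+\varphi_zq_\ep)\,d\fm+o(1)$. By Proposition
\ref{p:struct}(i)--(ii), it differs asymptotically by at most $C\cD$ from
$2\int\nabla u\cdot(\nabla_x\varphi+\varphi_z\nabla u)\,dx$. On $\cS^c$ the
integrand is at most $C\ep^{-2}(\De u_\ep)^2\kappa(\De u_\ep)+C|\xi|^2$. Since
$\fm(\cS^c)\le C\ep/\eta_\ep^2\to0$, the conclusion follows from Proposition
\ref{p:struct}(iii).
\end{proof}

\section{The Hilbert Space Representation}\label{s:lift}

Given $u$ and $x$, we write $u_y=u(x+\ep y)$ and
\begin{gather*}
U(y)=\Phi(u_y),\qquad W_u(x)=\int U\,d\gamma,\\
\rho(x)=1-|W_u|^2=\int|U-W_u|^2d\gamma
=\iint\big(1-\kappa(u_y-u_{y'})\big)\,d\gamma\,d\gamma .
\end{gather*}
The pair $(y,y')$ corresponds to the bond $(x+\ep y',y-y')$, and $y-y'$ has law
$\gamma_2$. On $L^2(\T;H)$ we use the norm
$\|W\|_\ep^2=(2\lambda\ep)^{-1}\int|W|^2dx$. Then
\[
E_\ep(u)=\frac1{2\lambda\ep}\int\rho\,dx=\frac1{2\lambda\ep}-\|W_u\|_\ep^2 .
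\]
Given a variation $b$, we define $A=A_1+A_2$, where
\begin{gather*}
A_1(x)=-\int(y\cdot X(x))\,U(y)\,d\gamma=-\ep\,X\cdot\nabla W_u,\\
A_2(x)=\ep\int\varphi(x,u_y)\Phi'(u_y)\,d\gamma .
\end{gather*}
Since $y\cdot X(x)$ has zero mean, $|A_1|\le C\sqrt\rho$. By \eqref{Phi},
$|A_2|\le C\sqrt\ep$.

Finally, let $I$ be the Gaussian isoperimetric function, defined by
$I(m)=\int_{\{y_1>r\}}y_1\,d\gamma$ when $\gamma\{y_1>r\}=m$. It satisfies
\[
I(m)=I(1-m),\qquad I(m)^2\le m(1-m),\qquad \int_0^1I\,dm=\frac\lambda2,
\]
and $I(m)/m+|I'(m)|\le C\sqrt{\log(1/m)}$ for $m\le1/2$.

\subsection{Statement of the results}
\begin{lemma}\label{l:mm}
\begin{enumerate}
\item[(i)] The function $u^{k+1}$ in \eqref{scheme} minimizes
$v\mapsto E_\ep(v)+\|W_v-W_{u^k}\|_\ep^2$ among all measurable functions. If
$|u^k|\le M$, then $|u^{k+1}|\le M$.
\item[(ii)] Uniformly in $x$,
\[
\ep\,\partial_sW_{T_su}\big|_{s=0}=A+O(\ep),\qquad W_{T_hu}=W_u+\ep A+O(\ep^2).
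\]
\end{enumerate}
\end{lemma}

Now we extend a potential from the curve $\Phi$ to the unit ball of $H$. The
values $\Phi(a)$ describe the bulk, while the convex combinations of two of them
describe a transition layer.

\begin{prop}\label{p:lift}
For $L\ge4$ and small $\ep$ there exists a function $\Lambda[g](x,W)$, smooth for
$|W|\le1$ and linear in $g$, with $\nabla_x\Lambda[g]=\Lambda[\nabla_xg]$, such
that $Y=\nabla_W\Lambda[g]$ has the following properties, uniformly in $x$.
\begin{enumerate}
\item[(i)] $Y$ and its Lipschitz constant in $W$ are bounded by $C\sqrt L$.
\item[(ii)] Uniformly for $|a|\le M$,
\[
\Lambda[g](\Phi(a))=g(a)+o(1),\qquad
\lambda Y(\Phi(a))=\tfrac12\ep\,g_z(a)\Phi'(a)+o(\sqrt\ep).
\]
\item[(iii)] Let $c>0$ be fixed, let $|a_\pm|\le M$ with $a_+-a_-\ge c$, and let
$W_0=m\Phi(a_+)+(1-m)\Phi(a_-)$ with $m\in[0,1]$. If $\ep$ is small, depending
also on $c$, then
\[
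\big|\lambda Y(W_0)-(g(a_+)-g(a_-))I(m)(\Phi(a_+)-\Phi(a_-))\big|^2
\le Ce^{-L/2}m(1-m)+C\ep .
\]
\end{enumerate}
\end{prop}

The following is the key estimate. In it $\Lambda$ and $Y$ are evaluated at
$(x,W_{u_\ep}(x))$.

\begin{thm}\label{thm:key}
For small $\ep$ we have $\|A\|_\ep+\|Y\|_\ep\le C\sqrt L$. Moreover, for every
admissible sequence,
\begin{enumerate}
\item[(i)] $\Lambda[g]\to g(\cdot,u)$ in $L^1(\T)$;
\item[(ii)] $2\langle A,\lambda Y\rangle_\ep\to\delta G(u,b)$;
\item[(iii)] $\limsup\|A-\lambda Y\|_\ep^2\le16\,|\bb-\bg|_u^2+C(L\cD+e^{-L/8})$.
\end{enumerate}
\end{thm}

\subsection{Construction of the extension}
\begin{proof}[Proof of Lemma \ref{l:mm}]
Up to a constant, the functional in (i) is
\[
-2\langle W_v,W_{u^k}\rangle_\ep
=-\frac1{\lambda\ep}\iint\kappa\big(v(x)-u^k(x+\ep\xi)\big)\,d\gamma_2\,dx,
\]
which is minimized pointwise by \eqref{scheme}. The function in \eqref{scheme} is
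strictly increasing for $z\le-M$ and strictly decreasing for $z\ge M$. This proves
(i). If $k_\ep$ is the density of $\ep y$ under $\gamma$, then
\[
W_{T_su}(x)=\int_{\R^n}k_\ep(x-x'-sX(x'))\,J_s(x')\,
\Phi\big(u(x')+s\varphi(x',u(x'))\big)\,dx'.
\]
By \eqref{Phi}, the second $s$-derivative is $O(\ep^{-2})$ for $|s|\le h$. The
first one at $s=0$ is
\[
\int\Big(\Big(\dv X(x+\ep y)-\frac{y\cdot X(x+\ep y)}\ep\Big)U(y)
+\varphi(x+\ep y,u_y)\Phi'(u_y)\Big)d\gamma=\frac A\ep+O(1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:lift}]
\emph{Step 1: definition.} Let $\chi_L$ be a cut-off function, symmetric about
$1/2$, vanishing outside $[e^{-L},1-e^{-L}]$, equal to $1$ on
$[2e^{-L},1-2e^{-L}]$, and with $|\chi_L'|\le Ce^L$. Let $F$ be defined by $F(0)=0$
and $F'=c_L\chi_LI$, where $c_L$ is chosen so that $F(1)=1$. Then
$F(1-m)=1-F(m)$, and
\begin{equation}\label{F}
|F''|\le C\sqrt L,\qquad
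\big|\tfrac\lambda2F'(m)-I(m)\big|^2\le Ce^{-L/2}m(1-m).
\end{equation}
In particular $F'(m)\le C\sqrt L\,m$ and $F(m)\le C\sqrt L\,m^2$.

Let $\zeta,\zeta_0$ be smooth steps from $0$ to $1$, with transitions in
$[1/4,1/2]$ and $[1/3,9/20]$ respectively. For $m_\pm\in[0,1]$ we set
$\mu=(1+m_+-m_-)/2$ and
\[
\Theta(m_+,m_-)=\zeta_0(m_+^2+m_-^2)\cdot
\begin{cases}
F(\mu)\,\zeta(m_+/\mu)&\text{if }m_+\le m_-,\\
1-F(1-\mu)\,\zeta(m_-/(1-\mu))&\text{if }m_+\ge m_- .
\end{cases}
\]
Near the diagonal both expressions give $\zeta_0F(\mu)$, so $\Theta$ is smooth. We
shall use that
\begin{enumerate}
\item[(a)] $\Theta=F(\mu)$ in a neighborhood of the segment $m_++m_-=1$;
\item[(b)] $\Theta=0$ near $\{m_+=0,\ m_-^2\ge1/2\}$, and $\Theta=1$ near
$\{m_-=0,\ m_+^2\ge1/2\}$.
\end{enumerate}

Let $\theta$ be a smooth step from $0$ to $1$, with transition in $[-1,1]$ and
$\theta(-r)=1-\theta(r)$. We set $\delta=\ep^{1/3}$ and
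$\theta_s(z)=\theta((z-s)/\delta)$. For $W\in H$ with $|W|\le1$ we define
\begin{gather*}
\Theta_s(W)=\Theta\big(|\theta_sW|,|(1-\theta_s)W|\big),\\
\Lambda[g](x,W)=g(x,-M-1)+\int_{-M-1}^{M+1}g_z(x,s)\,\Theta_s(W)\,ds .
\end{gather*}

\emph{Step 2: proof of (i).} As a function of $W$, $m_+=|\theta_sW|$ has gradient
$\theta_s^2W/m_+$, of norm at most $1$, and Hessian bounded by $C/m_+$. The same
holds for $m_-$. Let us consider the region $m_+\le m_-$, the other one being
symmetric. There $m_-\ge2/5$ on the support of $\zeta_0$. The factor
$F(\mu)\zeta(m_+/\mu)$ vanishes unless $m_+\ge\mu/4\ge e^{-L}/4$. Its first
derivatives in $m_\pm$ are bounded by $C\sqrt L\,\mu\le C\sqrt L\,m_+$, and its
second derivatives by $C\sqrt L$. Since $m_+^2+m_-^2$ is quadratic in $W$, it
follows that $\Theta_s$ is smooth, with gradient and Hessian bounded by
$C\sqrt L$.

\emph{Step 3: proof of (ii).} Let $W=\Phi(a)$. Then $W^2dz$ is a Gaussian
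probability measure with mean $a$ and variance $\ep/(8\lambda)$. If
$|s-a|\ge2\delta$, by (b) the function $\Theta_s$ is locally constant, equal to
$1$ for $s<a$ and to $0$ for $s>a$. This proves the first claim.

Let $|s-a|<2\delta$ and $\tau_s=\theta_s(a)$. Then
$m_+^2=\tau_s^2+O(\ep/\delta^2)$ and $m_-^2=(1-\tau_s)^2+O(\ep/\delta^2)$, so (a)
applies and
\begin{equation}\label{gradTheta}
\nabla\Theta_s(W)=\frac{F'(\mu)}2
\Big(\frac{\theta_s^2}{m_+}-\frac{(1-\theta_s)^2}{m_-}\Big)W .
\end{equation}
Since $F'$ vanishes near $0$ and $1$, we obtain that
$Y(\Phi(a))=\hat g\,\Phi(a)+O_L(\ep/\delta)$, where
\[
\hat g(z)=\frac12\int g_z(s)F'(\tau_s)
\Big(\frac{\theta_s(z)^2}{\tau_s}-\frac{(1-\theta_s(z))^2}{1-\tau_s}\Big)ds .
\]
The function $F'(\tau_s)(2\tau_s-1)$ is odd about $s=a$, hence
$\hat g(a)=O_L(\delta^2)$. Moreover
\[
\hat g'(a)=2\int g_z(s)F'(\tau_s)\theta_s'(a)\,ds=2g_z(a)+O_L(\delta),\qquad
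\hat g''=O_L(1/\delta).
\]
By Taylor's formula $Y(\Phi(a))=2g_z(a)(z-a)\Phi(a)+O_L(\ep^{2/3})$ in $H$. By
\eqref{Phi}, this is the second claim.

\emph{Step 4: proof of (iii).} If $m\le e^{-L}$, then (i) and (ii) give
$|Y(W_0)|\le C\sqrt L\,m+C\sqrt\ep$. Also $I(m)^2\le Ce^{-L/2}m$, and the estimate
follows. The case $m\ge1-e^{-L}$ is symmetric.

Now let $e^{-L}\le m\le1-e^{-L}$. For $a_-+2\delta<s<a_+-2\delta$, property (a) and
\eqref{gradTheta} give
$\nabla\Theta_s(W_0)=\frac12F'(m)(\Phi(a_+)-\Phi(a_-))+o(1)$. For
$s<a_--2\delta$ and $s>a_++2\delta$ we have $\nabla\Theta_s(W_0)=0$ by (b), because
$|W_0|^2\ge1/2$. The remaining values of $s$ have measure $8\delta$. Therefore
\[
Y(W_0)=\tfrac12F'(m)(g(a_+)-g(a_-))(\Phi(a_+)-\Phi(a_-))+o(1),
\]
and we conclude by \eqref{F}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:key}}
We write $W=W_{u_\ep}$, and we pass to subsequences freely.

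\emph{Step 1: the nearest point of the curve.} Let $a=a(x)\in[-M,M]$ be a
measurable maximizer of $z\mapsto\langle W,\Phi(z)\rangle$. We claim that
\begin{equation}\label{near}
\int|U-\Phi(a)|^2d\gamma\le2\rho,\qquad|W-\Phi(a)|\le C\rho .
\end{equation}
The first inequality holds because
$\langle W,\Phi(a)\rangle\ge\int\langle W,U\rangle\,d\gamma=|W|^2$. For the second
one, let $\mathbf t=\Phi'(a)/|\Phi'(a)|$. Then
\[
\Phi(z)-\Phi(a)=\langle\Phi(z),\mathbf t\rangle\mathbf t+O(|\Phi(z)-\Phi(a)|^2),
\]
by Taylor's formula if $|z-a|\le\sqrt\ep$, and trivially otherwise. We integrate
this relation with $z=u_y$, and we use that $\langle W,\mathbf t\rangle=0$.

By \eqref{near} and Proposition \ref{p:lift},
\begin{equation}\label{Ybulk}
\lambda Y=\tfrac12\ep\,g_z(x,a)\Phi'(a)+o(\sqrt\ep)+R_1,\qquad|R_1|\le C\sqrt L\,\rho .
\end{equation}
Since $\rho\le1$ and $\int\rho\,dx\le C\ep$, the bounds on $\|A\|_\ep$ and
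$\|Y\|_\ep$ follow.

\emph{Step 2: proof of (i) and (ii).} By \eqref{near}, $a\to u$ in measure, and
$\Lambda[g](W)=\Lambda[g](\Phi(a))+O_L(\rho)$. This proves (i). We also have that
$\sqrt\ep\,|\Phi'(z)-\Phi'(a)|\le C|\Phi(z)-\Phi(a)|$ for every $z$. Hence
\begin{equation}\label{A2}
\begin{gathered}
\sqrt\ep\,\big(\Phi'(u_y)-\Phi'(a)\big)\to0\quad\text{boundedly and in measure},\\
A_2=\ep\,\varphi(x,u)\Phi'(a)+o(\sqrt\ep)\quad\text{in }L^2(\T;H).
\end{gathered}
\end{equation}
Now $2\langle A,\lambda Y\rangle_\ep=\ep^{-1}\int\langle A,Y\rangle\,dx$. By
\eqref{Ybulk} and \eqref{A2}, the contribution of $A_2$ tends to
$\int g_z\varphi\,dx$. The contribution of $A_1$ is
\[
-\int\langle Y,X\cdot\nabla W\rangle\,dx
=\int\big(\Lambda[g]\dv X+X\cdot\Lambda[\nabla_xg]\big)\,dx,
\]
and we pass to the limit by (i). This proves (ii).

\emph{Step 3: estimate outside the jump set.} Let $\sigma$ be the $x$-marginal of
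$\sigma_1+\sigma_2$, so that $\sigma(\T)=\cD$. The shift $\ep y'$ in the
correspondence between pairs and bonds does not affect weak limits. Thus
\[
\frac{\rho}{2\lambda\ep}\,dx\wto\bar\mu:=|\nabla u|^2dx+\hn\lfloor S_u+\sigma .
\]
Let $\Pi$ be the weak limit of $(2\lambda\ep)^{-1}|A-\lambda Y|^2dx$. We have to
estimate $\Pi(\T)$.

Let $\rho_1$ be the part of the double integral $\rho$ which comes from bonds in
$\cS^c$. Then $\rho^2\le\lambda\eta_\ep^2\rho+\rho_1$. Writing $\xi=y-y'$, we have
that
\begin{gather*}
A_1+\ep(X\cdot\nabla u)\Phi'(a)=-\frac12\iint(\xi\cdot X)\,\Xi\,d\gamma\,d\gamma,\\
\Xi:=U(y)-U(y')-\ep(\xi\cdot\nabla u(x))\Phi'(a).
\end{gather*}
On $\cS$ we have $U(y)-U(y')=\ep q_\ep\Phi'(u_{y'})+O(\sqrt\ep\,\eta_\ep|q_\ep|)$.
By \eqref{A2} and the continuity of translations in $L^2$,
\[
\Xi=(U(y)-U(y'))1_{\cS^c}
+\ep\,(q_\ep-\xi\cdot\nabla u)(x+\ep y',\xi)\,\Phi'(u_{y'})+o(\sqrt\ep)
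\]
in $L^2(dx\,d\gamma\,d\gamma)$. Together with \eqref{Ybulk}, \eqref{A2} and the
Cauchy--Schwarz inequality, this gives
$A-\lambda Y=\ep(\varphi-X\cdot\nabla u-g_z/2)\Phi'(a)+R_2$, where
\[
|R_2|^2\le CL\rho_1+C\ep\iint(q_\ep-\xi\cdot\nabla u)^2\,d\gamma\,d\gamma+o(\ep)
\]
and the last term is meant in $L^1(\T)$. By Proposition \ref{p:struct}(ii) we
conclude that
\begin{equation}\label{offS}
\Pi(\T\setminus S_u)\le2\int(\varphi-X\cdot\nabla u-g_z/2)^2\,dx+CL\cD .
\end{equation}

\emph{Step 4: bad bonds.} Let us fix $\alpha_-<\alpha_+$, a unit vector $\nu_0$,
and $0<\eta\le\min\{1,(\alpha_+-\alpha_-)/4\}$. Let
$J_\pm=\,]\alpha_\pm-\eta,\alpha_\pm+\eta[$. A bond is \emph{good} if $u_\ep$ takes
a value in $J_+$ at one end and a value in $J_-$ at the other, and the first end
is further in the direction $\nu_0$. All other bonds are \emph{bad}. Let
$\beta(x)$ be the part of $\rho(x)$ which comes from bad bonds, and let
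$\mu_{\rm bad}$ be the weak limit of $(2\lambda\ep)^{-1}\beta\,dx$. We claim that
on the set
\[
S'=\{x\in S_u:\ |u^+-\alpha_+|<\eta/2,\ |u^--\alpha_-|<\eta/2,\ |\nu-\nu_0|<\eta\}
\]
we have that
\begin{equation}\label{bad}
\mu_{\rm bad}\le2\sigma+2\eta\,\hn .
\end{equation}

Indeed, let $f=f_+-f_-$, where $f_\pm\in C_c^\infty(J_\pm;[0,1])$ equal $1$ within
distance $\eta/2$ of $\alpha_\pm$. Then $\sign(\xi\cdot\nu_0)\De f(u_\ep)$ is at
most $2$ on good bonds and at most $1$ on bad ones. Distinguishing whether
$|\De u_\ep|>K\sqrt\ep$ or not, for every $K,r>0$ we obtain that
\[
\frac{\sign(\xi\cdot\nu_0)\De f(u_\ep)}{2\lambda\ep}
\le\frac{(2-1_{\rm bad})\,e_\ep}{1-e^{-\lambda K^2}}+re_\ep+C_{K,r,f}.
\]
Since $\int\sign(\xi\cdot\nu_0)\,\xi\,d\gamma_2=2\lambda\nu_0$, the
$\gamma_2$-integral of the left-hand side converges to $\nu_0\cdot Df(u)$ in the
sense of distributions. We restrict the limit inequality to $S'$, which is
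Lebesgue negligible, and then we let $r\to0$ and $K\to\infty$. We obtain that
$2(\nu\cdot\nu_0)\hn\le2\bar\mu-\mu_{\rm bad}$ on $S'$, and \eqref{bad} follows.

\emph{Step 5: a pointwise estimate.} We claim that for small $\ep$ and every $x$
\begin{equation}\label{point}
|A-\lambda Y|^2\le16\big(X\cdot\nu_0+g(\alpha_+)-g(\alpha_-)\big)^2\rho
+C\big(\eta^2+e^{-L/8}\big)\rho+CL\beta+C\ep,
\end{equation}
where $C$ does not depend on $\alpha_\pm$, $\eta$, $\nu_0$. If $\beta\ge\rho/3$,
this follows from $|A-\lambda Y|^2\le CL\rho+C\ep$. So we assume that
$\beta<\rho/3$.

Let $P_\pm=\{y:u_y\in J_\pm\}$, let $O=\{y:u_y>(\alpha_++\alpha_-)/2\}$, and let
$m=\gamma(O)$. Since $\rho\le\beta+2\gamma(P_+)\gamma(P_-)$, we have
$\beta<\gamma(P_+)\gamma(P_-)$. The pairs in $(O\setminus P_+)\times P_-$ and their
transposes are bad, and $1-\kappa\ge1/2$ on them. Hence
$\gamma(O\setminus P_+)\gamma(P_-)\le\beta$, and so $\gamma(P_+)\ge m/2$. In the
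same way $\gamma(P_-)\ge(1-m)/2$. In particular
\begin{equation}\label{mm}
m(1-m)\le4\gamma(P_+)\gamma(P_-)\le4\rho .
\end{equation}
The pairs in $O\times P_+$ and in $O^c\times P_-$ are bad, and
$|U(y)-U(y')|^2=2(1-\kappa)$. Averaging over $P_\pm$ we find values
$a_\pm\in J_\pm\cap[-M,M]$ such that
\begin{equation}\label{clusters}
\int_O|U-\Phi(a_+)|^2d\gamma\le\frac{4\beta}m,\qquad
\int_{O^c}|U-\Phi(a_-)|^2d\gamma\le\frac{4\beta}{1-m}.
\end{equation}
The corresponding $L^1$ norms are at most $2\sqrt\beta$.

Let $O_0=\{y\cdot\nu_0>r\}$ be the half-space with $\gamma(O_0)=m$, and let
$m'=\gamma(O\setminus O_0)=\gamma(O_0\setminus O)$. The pairs in
$(O\setminus O_0)\times(O_0\setminus O)$ have the wrong orientation, hence they are
bad. Integrating over these pairs the inequality
\[
1\le|\Phi(a_+)-\Phi(a_-)|\le|\Phi(a_+)-U(y)|+|U(y)-U(y')|+|U(y')-\Phi(a_-)|,
\]
we obtain that $m'^2\le Cm'\sqrt\beta$. Setting
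$U_0=\Phi(a_+)1_{O_0}+\Phi(a_-)1_{O_0^c}$, we have therefore that
\begin{equation}\label{model}
\int|U-U_0|\,d\gamma\le C\sqrt\beta,\qquad\int|U-U_0|^2d\gamma\le C\rho .
\end{equation}
To check the second bound, let for instance $m\le1/2$. Then
$\gamma(O\cup O_0)\le2m\le C\rho$ by \eqref{mm}, and on the complement of
$O\cup O_0$ we use \eqref{clusters}.

Now $\int(y\cdot X)U_0\,d\gamma=(X\cdot\nu_0)I(m)(\Phi(a_+)-\Phi(a_-))$. We use the
first bound in \eqref{model} where $|y|^2\le L$, and the second one elsewhere. It
follows that
\[
\big|A_1+(X\cdot\nu_0)I(m)(\Phi(a_+)-\Phi(a_-))\big|^2\le CL\beta+Ce^{-L/4}\rho .
\]
Moreover $W_0=\int U_0\,d\gamma$ satisfies $|W-W_0|\le C\sqrt\beta$, so that
$|Y(W)-Y(W_0)|^2\le CL\beta$. We recall also that $|A_2|^2\le C\ep$ and
$|g(a_\pm)-g(\alpha_\pm)|\le C\eta$. By Proposition \ref{p:lift}(iii) and
\eqref{mm},
\[
A-\lambda Y=-\big(X\cdot\nu_0+g(\alpha_+)-g(\alpha_-)\big)I(m)(\Phi(a_+)-\Phi(a_-))+R_3,
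\]
with $|R_3|^2\le C(\eta^2+e^{-L/8})\rho+CL\beta+C\ep$. Since
$I(m)^2|\Phi(a_+)-\Phi(a_-)|^2\le8\rho$, this proves \eqref{point}.

\emph{Step 6: conclusion.} We divide \eqref{point} by $2\lambda\ep$, pass to the
limit, and restrict to $S'$. By \eqref{bad}, on $S'$ we have that
\[
\Pi\le16\,(X\cdot\nu+[g])^2\,\hn+CL\sigma+C(L\eta+e^{-L/8})\bar\mu .
\]
For every $\eta_0>0$, countably many sets $S'$ with $\eta\le\eta_0$ cover $S_u$.
Letting $\eta_0\to0$ we obtain that
\[
\Pi(S_u)\le16\int_{S_u}(X\cdot\nu+[g])^2\,d\hn+C(L\cD+e^{-L/8}).
\]
Together with \eqref{offS}, this proves (iii).\qed

\section{Convergence of the Scheme}\label{s:conv}

Let $|u_0|\le M$ and $MS(u_0)<+\infty$. We start the scheme from functions
$u^0_\ep$ such that
\begin{equation}\label{data}
|u_\ep^0|\le M,\qquad u_\ep^0\to u_0\ \text{ in }L^2(\T),\qquad
E_\ep(u_\ep^0)\to MS(u_0).
\end{equation}
By Lemma \ref{l:basic}(i) and Proposition \ref{p:struct}, the choice
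$u_\ep^0=u_0$ is allowed.

\subsection{Statement of the results}
\begin{thm}\label{thm:conv}
Every sequence $\ep\to0$ has a subsequence along which
\begin{enumerate}
\item[(i)] $u_\ep(t)\to u(t)$ in $L^2(\T)$, locally uniformly for $t\ge0$;
\item[(ii)] $E_\ep(u_\ep(t))\to\cE(t)$ for every $t\ge0$;
\item[(iii)] $(u,\cE)$ is a dissipative solution with $u(0)=u_0$.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:weak}
Let $(u,\cE)$ be a limit as in Theorem \ref{thm:conv}, and let us assume that
$\cE(t)=MS(u(t))$ for almost every $t$. Then $u$ is a distributional solution, and
its velocity $\bv=(w,V)$ satisfies, for every $t\ge0$,
\begin{equation}\label{energy}
MS(u(t))+\int_0^t\Big(2\int w^2\,dx+\int_{S_u}V^2\,d\hn\Big)ds\le MS(u_0).
\end{equation}
\end{thm}

\subsection{Proofs}
Let us set $W^k=W_{u^k}$, $d_k=W^{k+1}-W^k$ and $E^k=E_\ep(u^k)$. Taking $v=u^k$
in Lemma \ref{l:mm}(i), we obtain that
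\begin{equation}\label{dis}
E^{k+1}+\|d_k\|_\ep^2\le E^k,\qquad\text{hence}\qquad\sum_k\|d_k\|^2_\ep\le E_\ep(u^0_\ep).
\end{equation}
We fix $b$, $g$, $L$ and $T$, and we denote by an index $k$ the quantities computed
with $u^k$ at time $kh$. Let $\mathcal G_k=\int\Lambda[g]_k\,dx$. By Proposition
\ref{p:lift}(i) and Taylor's formula, for both $j=k$ and $j=k+1$,
\begin{equation}\label{dG}
\mathcal G_{k+1}-\mathcal G_k=2\ep\langle\lambda Y_j,d_k\rangle_\ep
+h\int\Lambda[g_t]_j\,dx+O_L\big(\ep\|d_k\|_\ep^2+h\sqrt\ep\big).
\end{equation}
By \eqref{dis}, the sum of the remainders over $kh\le T$ tends to $0$.

\begin{proof}[Proof of Theorem \ref{thm:conv}]
\emph{Step 1: compactness.} Let $g=\psi(x)z$, with $\psi$ smooth. By Lemma
\ref{l:basic}(iii) and Theorem \ref{thm:key}(i),
$\mathcal G_k-\int\psi u^k\,dx\to0$ uniformly in $k$. From \eqref{dis}, \eqref{dG}
and the bound on $\|Y\|_\ep$ we obtain that
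\[
\Big|\int\psi\,(u_\ep(t)-u_\ep(s))\,dx\Big|\le C_\psi\sqrt{|t-s|}+o(1),
\]
uniformly for $s,t\le T$. Lemma \ref{l:basic}(iii) and the Ascoli--Arzel\`a
argument give (i), with $u$ continuous. Statement (ii) follows from \eqref{dis}
and Helly's theorem. For each $t$ the sequence $\{u_\ep(t)\}$ is admissible, hence
$\cD(t)\ge0$. Moreover $\cD(0)=0$ by \eqref{data}.

\emph{Step 2: the inequality.} We take $v=T_hu^k$ in Lemma \ref{l:mm}(i). By
\eqref{taylorE} and Lemma \ref{l:mm}(ii),
\[
E^{k+1}+\|d_k\|_\ep^2\le E^k+h\,\delta E_\ep(u^k,b)+h\|A_k\|_\ep^2+O(h\sqrt\ep).
\]
We add \eqref{dG} with $j=k$, and we use that
$2\ep\langle\lambda Y_k,d_k\rangle_\ep\le\|d_k\|_\ep^2+h\|\lambda Y_k\|_\ep^2$. The
terms $\|d_k\|_\ep^2$ cancel. Up to remainders whose sum tends to $0$, we find that
\begin{multline*}
E^{k+1}+\mathcal G_{k+1}-E^k-\mathcal G_k\\
\le h\Big(\delta E_\ep(u^k,b)+2\langle A_k,\lambda Y_k\rangle_\ep
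+\int\Lambda[g_t]_k\,dx+\|A_k-\lambda Y_k\|_\ep^2\Big).
\end{multline*}
We sum over $k$, and write the right-hand side as an integral in $t$. The
integrand is bounded uniformly in $\ep$, and it changes by $O_L(h)$ if the test
functions are evaluated at $t$ instead of $kh$. For each $t$ its upper limit is
estimated by Proposition \ref{p:var} and Theorem \ref{thm:key}. Therefore
\eqref{diss} follows from Fatou's lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weak}]
Let $b$ and $g$ be compactly supported in time. The derivative of the functional in
Lemma \ref{l:mm}(i) along $T_su^{k+1}$ vanishes at $s=0$. By Lemma \ref{l:mm}(ii),
\[
h\,\delta E_\ep(u^{k+1},b)+2\ep\langle A_{k+1},d_k\rangle_\ep=O(\ep^{3/2}\|d_k\|_\ep).
\]
We sum over $k$ this relation and \eqref{dG} with $j=k+1$, and we subtract the
results. By \eqref{dis},
\[
\sum_kh\Big(\delta E_\ep(u^{k+1},b)-\int\Lambda[g_t]_{k+1}\,dx\Big)
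=2\ep\sum_k\langle\lambda Y_{k+1}-A_{k+1},d_k\rangle_\ep+o(1).
\]
We apply the Cauchy--Schwarz inequality and \eqref{dis}. Then we let $\ep\to0$,
using Proposition \ref{p:var} and Theorem \ref{thm:key} with $\cD=0$, and finally
we let $L\to\infty$. This gives
\begin{equation}\label{EL}
\Big|\int_0^\infty\Big(\delta MS(u,b)-\int g_t\,dx\Big)dt\Big|
\le8\sqrt{MS(u_0)}\,\|\bb-\bg\|_{\mathcal V}.
\end{equation}

The velocities $\bg$ are dense in $\mathcal V$. Indeed, if $(w,V)$ is orthogonal to
all of them, the choice $g=\psi(x,t)z$ gives
$w\,dx\,dt=(u^+-u^-)V\,\hn\lfloor S_u\,dt$. These measures are mutually singular,
so both vanish. The velocities $\bb$ are dense too: orthogonality with $X=0$ gives
$w=0$, and then a general $X$ gives $V=0$. The same is true on any time interval.

By \eqref{EL} with $b=0$ and the Riesz theorem, there exists $\bv\in\mathcal V$
satisfying \eqref{W1}. We substitute \eqref{W1} in \eqref{EL} and let $\bg\to\bb$,
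and we obtain \eqref{W2}. Finally, let us use \eqref{diss} on $[0,t]$ with test
functions supported in $]0,t[$, and let $L\to\infty$. By \eqref{W1} and \eqref{W2},
\[
\cE(t)-\cE(0)\le\int_0^t\Big(-\langle\bb+\bg,\bv\rangle_u+\langle\bg,\bb\rangle_u
+16|\bb-\bg|_u^2\Big)ds .
\]
Letting both $\bb$ and $\bg$ tend to $\bv1_{]0,t[}$, we obtain \eqref{energy}.
\end{proof}

\section{Weak-Strong Uniqueness}\label{s:uniq}

We can now state our main result.

\begin{thm}\label{thm:main}
Let $u^*$ be a classical solution of \eqref{flow} on $[0,T]$.
\begin{enumerate}
\item[(i)] Every dissipative solution $(u,\cE)$ with $u(0)=u^*(0)$ satisfies
$u(t)=u^*(t)$ and $\cE(t)=MS(u^*(t))$ for every $t\in[0,T]$.
\item[(ii)] Let $u_\ep$ be given by the scheme \eqref{scheme}, with initial data
satisfying \eqref{data} for $u_0=u^*(0)$. Then, as $\ep\to0$,
\[
\sup_{t\in[0,T]}\|u_\ep(t)-u^*(t)\|_{L^2(\T)}\to0,
\]
and $E_\ep(u_\ep(t))\to MS(u^*(t))$ for every $t\in[0,T]$.
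\end{enumerate}
\end{thm}

\subsection{Proofs}
Let $M$ be a bound for $u$ and $u^*$. All estimates below are for $|z|,|z'|\le M$,
and constants may depend on $u^*$.

Let $d(x,t)$ be the signed distance from $K_t$, positive on the side of the larger
trace. We choose $r\in\,]0,1/4[$ and $c_0>0$ so small that $d$ is smooth on
$\{|d|<4r\}$, and that on this set there exist smooth functions $u_\pm$ with
\[
u^*=u_\pm\ \text{ where }\pm d>0,\qquad u_+-u_-\ge4c_0 .
\]
We set $v_\pm=z-u_\pm$. For $i=1,2$ let $\chi_i$ be a cut-off function of $d$, equal
to $1$ for $|d|\le ir$ and to $0$ for $|d|\ge(i+1)r$. If $K_t$ is empty, we take
$\chi_i=0$. Let $\vartheta(x,t,z)\in[0,1]$ be smooth, equal to $1$ for
$v_+\ge-c_0$ and to $0$ for $v_-\le c_0$. We denote by $\mathcal K_t$ the closure
of the graph of $u^*(t)$, and we set
\[
Z_t=\{(x,u_+(x,t),u_-(x,t),\nabla d(x,t)):x\in K_t\}.
\]

The first lemma provides a calibration of the jump set with a quadratic margin.

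\begin{lemma}\label{l:cal}
There exists a smooth field $\Psi(x,t,z)\in\R^n$ such that
\begin{enumerate}
\item[(i)] $p:=\frac12\Psi_z$ equals $\nabla u^*$ on the graph of $u^*$;
\item[(ii)] $\Psi(x,t,u_\pm)=\pm\frac12(1-d^2)\nabla d$ for $|d|\le r$;
\item[(iii)] for $z>z'$ and $|\nu|=1$, the function
$\ell=1-(\Psi(x,t,z)-\Psi(x,t,z'))\cdot\nu$ satisfies
$\dist^2((x,z,z',\nu),Z_t)\le C\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $k_0\in C_c^\infty(]-1,1[)$ satisfy $k_0(0)=1$ and $0\le k_0(v)\le1-v^2$ for
$|v|\le1$. For $\tau\in\,]0,c_0[$ to be chosen, let $k(v)=k_0(v/\tau)$ and
$j(v)=vk(v)$. We define
\begin{gather*}
\Psi=\tfrac12\big(k(v_+)-k(v_-)\big)\chi_1(1-d^2)\nabla d+P,\\
P=2\chi_2\big(j(v_+)\nabla u_++j(v_-)\nabla u_-\big)+2(1-\chi_2)j(z-u^*)\nabla u^* .
\end{gather*}
Then (i) and (ii) hold. Let $z>z'$, and let $[\,\cdot\,]$ denote the difference of
the values at $z$ and $z'$. If $|d|\ge2r$, then $|[\Psi]|\le C\tau\le1/2$ for small
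$\tau$, and (iii) is clear. Otherwise we set
\[
\varrho^2=\big(v_+(z)^2\wedge\tau^2\big)+\big(v_-(z')^2\wedge\tau^2\big).
\]
Since $z>z'$, the numbers $k(v_-(z))$ and $k(v_+(z'))$ cannot both be non-zero.
Hence
\[
-\frac12\le\frac12[k(v_+)-k(v_-)]\le1-\frac{\varrho^2}{2\tau^2},
\]
and the modulus of the middle term is at most $1-\varrho^2/(4\tau^2)$. Moreover
$|[P]|\le C\varrho$. By the Neumann condition $\nabla d\cdot\nabla u_\pm=O(|d|)$, so
that $|\nabla d\cdot[P]|\le C|d|\varrho$. These constants do not depend on $\tau$.
Therefore
\[
|[\Psi]|^2\le\Big(1-\frac{\varrho^2}{4\tau^2}\Big)(1-d^2)+C|d|\varrho+C\varrho^2
\le1-\frac{\varrho^2+d^2}4,
\]
provided that $\tau$ is small enough. We fix such a $\tau$. Then (iii) follows from
$|[\Psi]-\nabla d|\le C(\varrho+|d|)$ and the identity
$2\ell=1-|[\Psi]|^2+|\nu-[\Psi]|^2$.
\end{proof}

Now we define the variation $b=(X,\varphi)$, a weight $\omega$, and the potential
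$g$. Writing $\dot f=\partial_tf+X\cdot\nabla f$, we set
\begin{align*}
X&=-\chi_1\,\partial_td\,\nabla d,\\
\varphi&=\chi_2\big(\vartheta\dot u_++(1-\vartheta)\dot u_-\big)+(1-\chi_2)\dot u^*,\\
\omega&=\chi_1\big(v_+^2v_-^2+(d\vee0)-d\,\vartheta\big)+(1-\chi_1)(z-u^*)^2,\\
g&=|p|^2+\dv_x\Psi+\omega-\chi_1(d\vee0).
\end{align*}
The functions $X$, $\varphi$, $g$ are smooth, and we extend them smoothly to $t>T$.
Since $(d\vee0)-d\vartheta=|d|\,|1_{\{d>0\}}-\vartheta|$, the weight $\omega$ is
non-negative, and it vanishes on $\mathcal K_t$. For $|d|\ge r$ it is comparable to
$(z-u^*)^2$. For $|d|<r$ it is comparable to $v_\pm^2$ near the branch $u_\pm$ which
coincides with $u^*$, and to $v_\mp^2+|d|$ near the other branch. Elsewhere it is
bounded away from zero. Consequently
\begin{equation}\label{om}
\dist^2((x,z),\mathcal K_t)\le C\omega .
\end{equation}

For $|v|\le M$ with $MS(v)<+\infty$ we define the relative energy
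\[
R(t,v)=\int\big(|\nabla v-p|^2+\omega\big)\,dx+\int_{S_v}\ell(x,t,v^+,v^-,\nu)\,d\hn .
\]
The divergence of $\Psi(x,t,v(x))$ has zero integral. Hence, by \eqref{chain},
\begin{equation}\label{Rid}
R(t,v)=MS(v)+G(t,v)+c(t),\qquad c(t):=\int\chi_1(d\vee0)\,dx .
\end{equation}

\begin{lemma}\label{l:rel}
For every such $v$ and every $t\in\,]0,T[$,
\begin{gather}
\delta MS(v,b)+\delta G(v,b)+\int g_t\,dx+c'(t)\le CR(t,v),\label{R1}\\
|\bb-\bg|_v^2\le CR(t,v).\label{R2}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{Rid}, the left-hand side of \eqref{R1} is the derivative of
$R(t+s,T_sv)$ at $s=0$. We compute it from the definition of $R$. The Jacobians
contribute at most $CR$, so we only have to differentiate the three integrands
along the deformation. Let $\mathfrak D=\partial_t+X\cdot\nabla_x+\varphi\,\partial_z$.
This field is tangent to the graph of $u^*$.

\emph{Step 1: the gradient term.} The derivative of $\nabla v-p$ is
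\[
(\varphi_z\,\mathrm{Id}-\nabla X^T)(\nabla v-p)+f,\qquad
f:=\nabla_x\varphi+\varphi_zp-\nabla X^Tp-\mathfrak Dp .
\]
Differentiating the identities $\varphi(x,t,u^*)=\dot u^*$ and
$p(x,t,u^*)=\nabla u^*$, we see that $f=0$ on $\mathcal K_t$. By \eqref{om},
$|f|^2\le C\omega$. Thus the derivative of $|\nabla v-p|^2$ is at most
$C(|\nabla v-p|^2+\omega)$.

\emph{Step 2: the weight.} We show that $|\mathfrak D\omega|\le C\omega$ for
$d\ne0$. For $|d|\ge r$ this holds because $\omega$ is smooth, vanishes to second
order on the graph, and $\mathfrak D$ is tangent to the graph. For $|d|<r$ we have
$\mathfrak Dd=0$. If in addition $|v_\pm|<c_0$, then $\mathfrak Dv_\pm=0$ and
$\mathfrak D\vartheta=0$, so $|\mathfrak D\omega|\le Cv_\pm^2\le C\omega$. At the
remaining points $\omega$ is bounded away from zero.

\emph{Step 3: the surface term.} The derivative of $\ell$ is $\mathfrak N\ell$,
where $\mathfrak N$ is the smooth field in the variables $(t,x,z,z',\nu)$ with
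components
\[
\big(1,\;X,\;\varphi(x,t,z),\;\varphi(x,t,z'),\;
-\nabla X^T\nu+(\nu\cdot\nabla X\,\nu)\nu\big).
\]
The flow of $X$ transports $K_t$, and $\varphi$ transports the traces of $u^*$.
Hence $\mathfrak N$ is tangent to $Z=\bigcup_t\{t\}\times Z_t$. The function $\ell$
vanishes on $Z$ and is non-negative near it, so its differential vanishes on $Z$.
Differentiating this fact along $\mathfrak N$, we see that $\mathfrak N\ell$ and its
differential vanish on $Z$ as well. By Lemma \ref{l:cal}(iii),
$|\mathfrak N\ell|\le C\ell$. This completes the proof of \eqref{R1}.

\emph{Step 4: proof of \eqref{R2}.} Here we use the first and third equations in
\eqref{flow}. On the graph of $u^*$ we have $\omega_z=0$, and therefore
\[
g_z=2\dv_xp+2p_z\cdot p=2\dv\big(p(x,t,u^*)\big)=2\Delta u^*=2\partial_tu^*
=2(\varphi-X\cdot p).
\]
By \eqref{om} it follows that
$(\varphi-X\cdot\nabla v-g_z/2)^2\le C(|\nabla v-p|^2+\omega)$.

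On $K_t$, taking the divergence in Lemma \ref{l:cal}(ii), we find that
\[
(\dv_x\Psi)(x,t,u_\pm)=\pm\tfrac12\Delta d-2|\nabla u_\pm|^2 .
\]
Since $\Delta d$ is the mean curvature of $K_t$, on $Z_t$ we have that
\[
g(x,t,z)-g(x,t,z')=\Delta d-|\nabla u_+|^2+|\nabla u_-|^2=-V=-X\cdot\nu .
\]
By Lemma \ref{l:cal}(iii) it follows that $(X\cdot\nu+[g])^2\le C\ell$ on $S_v$.
Integrating the two estimates we obtain \eqref{R2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mathcal R(t)=\cD(t)+R(t,u(t))$. This function is bounded and non-negative,
and $\mathcal R(0)=0$. By \eqref{Rid} it equals $\cE(t)+G(t,u(t))+c(t)$. From
\eqref{diss} and Lemma \ref{l:rel} we obtain that
\[
\mathcal R(t_2)\le\mathcal R(t_1)+C\int_{t_1}^{t_2}\big(L\mathcal R(t)+e^{-L/8}\big)\,dt
\]
for all $0\le t_1<t_2\le T$ and $L\ge4$, with $C$ independent of $L$. If
$\mathcal R(t_1)=0$, Gronwall's lemma gives
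\[
\mathcal R(t_2)\le e^{CL(t_2-t_1)-L/8}.
\]
Letting $L\to\infty$, we find that $\mathcal R(t_2)=0$ whenever $t_2-t_1<1/(8C)$.
After finitely many steps, $\mathcal R=0$ on $[0,T]$. Hence $\cD(t)=0$, and
$\omega(x,t,u(x,t))=0$ for almost every $x$. By \eqref{om}, $u(t)=u^*(t)$. This
proves (i).

By Theorem \ref{thm:conv}, every sequence $\ep\to0$ has a subsequence along which
the scheme and its energies converge to a dissipative solution. By (i) this limit
is always $(u^*,MS(u^*))$ on $[0,T]$, and (ii) follows.
\end{proof}

\section{Examples}\label{s:ex}

\begin{example}
Let $n=1$. The jump set is finite, the curvature is zero, and the Neumann condition
makes the forcing term vanish. A classical solution is therefore a smooth solution
of the heat equation with Neumann conditions at fixed points, up to any time before
one of the jumps closes. By Theorem \ref{thm:main} the scheme converges to it, in
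agreement with the evolution obtained in \cite{g2}.
\end{example}

\begin{example}
Let $\partial\Omega_t$ be a smooth mean curvature flow. Then $u^*=1_{\Omega_t}$ is a
classical solution. On a characteristic function, one step of \eqref{scheme}
coincides with the thresholding of \cite{mbo}, up to exponentially small errors in
the values. More generally, let $x=(x',x'')$, let $\partial\Omega_t$ move by mean
curvature in the variables $x'$, and let $f(x'',t)$ be a smooth solution of the
heat equation. Then $u^*=1_{\Omega_t}(x')+f(x'',t)$ is a classical solution, and
the scheme approximates both evolutions at once.
\end{example}

\begin{example}
Let $n=2$, and let $u_0$ be a bounded function of finite energy whose jump set is a
network of arcs with junctions and free endpoints. Theorem \ref{thm:conv} provides
a dissipative solution for all times. If no energy is lost, then \eqref{W2} holds
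also for fields $X$ which do not vanish at these singular points. Where the solution
is regular enough to integrate by parts, such fields give the usual conditions:
angles of $120^\circ$ at a triple junction, and Griffith's balance between energy
release and length at an endpoint. Theorem \ref{thm:main} does not apply to these
data, and we leave open whether energy can be lost at such points.
\end{example}

\end{document}
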